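\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\rr}{\mathfrak r}
\newcommand{\A}{\mathbb A}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\ch}{\operatorname{char}}

\title{On the triviality of $\A^2$-fibrations over valuation rings and over regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ghosh and Gupta proved that an $\A^2$-fibration over a DVR is trivial if it becomes trivial over the integral closure in a finite field extension. We extend this to all valuation rings and Pr\"ufer domains. We then show that, for regular domains containing a field, it holds exactly in dimension at most one. In particular we construct an $\A^2$-fibration over $\bC^{[2]}$ and an $\A^2$-form over $\bR^{[2]}$ which are not locally trivial. This answers the $\A^2$-fibration problem in characteristic zero in the negative.
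\end{abstract}

\section{Introduction}

All rings and algebras are commutative with identity. We write $A=R^{[n]}$, and call $A$ \emph{trivial}, if the $R$-algebra $A$ is a polynomial ring in $n$ indeterminates. A \emph{variable} of $R^{[2]}$ is a member of a pair of generators. The residue field at $\p\in\Spec(R)$ is denoted by $\kappa(\p)$. An \emph{$\A^n$-fibration} over $R$ is a flat, finitely presented $R$-algebra $A$ such that $A\otimes_R\kappa(\p)=\kappa(\p)^{[n]}$ for all $\p\in\Spec(R)$.

Over a discrete valuation ring (DVR) containing $\bQ$, every $\A^2$-fibration is trivial, by a theorem of Sathaye \cite{S}. Asanuma showed that this fails in positive residue characteristic \cite[Theorem 5.1]{A}. The following criterion of Ghosh and Gupta \cite[Theorem 2.5]{GG} is valid in all characteristics.

\medskip\noindent
{\bf Theorem A.} Let $A$ be an $\A^2$-fibration over a DVR $R$, and let $\tilde R$ be the integral closure of $R$ in a finite extension of its field of fractions. If $A\otimes_R\tilde R=\tilde R^{[2]}$, then $A=R^{[2]}$.

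\medskip
Recently Ghosh \cite[Lemma 2.4]{Gh} replaced $\tilde R$ by any DVR dominating $R$ with algebraic residue field extension. Both proofs use an induction which needs the valuation to be discrete. This leads to the following question.

\medskip\noindent
{\bf Question 1.} Over which base rings does Theorem A remain true?

\medskip
Our first result (Theorem \ref{prufer}) removes all restrictions on the valuation and on the size of the extension.

\medskip\noindent
{\bf Theorem B.} Let $A$ be an $\A^2$-fibration over a Pr\"ufer domain $R$. Let $S\supseteq R$ be an integral domain with $\m S\neq S$ for every maximal ideal $\m$ of $R$. If $A\otimes_RS=S^{[2]}$, then $A\cong\Sym_R(P)$ for a projective module $P$ of rank two. In particular, if $R$ is a valuation ring of any rank, then $A=R^{[2]}$.

\medskip
It follows that over an arbitrary domain the hypothesis of Theorem A gives local triviality after blowing up the base (Corollary \ref{blowup}). Whether the blow-up is needed is part of the problem of Ve\u{\i}sfe\u{\i}ler and Dolga\v{c}ev \cite{VD}.

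\medskip\noindent
{\bf Question 2.} Is every $\A^2$-fibration over a two-dimensional regular local ring containing $\bQ$ trivial?

\medskip
This question is recorded as open in \cite[Section 4]{G}. Fibrations in characteristic zero which are not locally trivial were recently found in \cite{O} and generalised in \cite{ADWW}, but these are $\A^3$-fibrations. We show that the answer to Question 2 is negative, even under the hypothesis of Theorem A (Theorem \ref{geom}).

\medskip\noindent
{\bf Theorem C.} Let $k$ be any field and $R=k[a,t]=k^{[2]}$. There is an $\A^2$-fibration $A$ over $R$ with the following properties.
\begin{enumerate}
\item[(i)] $A\otimes_R\tilde R=\tilde R^{[2]}$, where $\tilde R$ is the integral closure of $R$ in a certain finite separable extension of $k(a,t)$.
\item[(ii)] $A\otimes_R\kappa[[a,t]]\neq\kappa[[a,t]]^{[2]}$ for every field $\kappa\supseteq k$.
\end{enumerate}

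For $k=\bC$ one can take
\[
A=R[1/N][x,y]\cap R[1/a][\ell,F/N],
\]
where $N=(t^3+a^6)^2-a^{10}t$ and, with $w=-(t^3+a^6)/a^6$,
\[
\ell=x+awy,\qquad F=y-a^{-2}\ell^2+a^{-1}w^4\ell .
\]
Theorems B and C settle Question 1 for regular domains containing a field (Corollary \ref{iff}).

\medskip\noindent
{\bf Theorem D.} Let $R$ be a Noetherian regular domain containing a field. Then $\dim R\leqslant1$ if and only if every $\A^2$-fibration over $R$ which becomes trivial over the integral closure of $R$ in a finite field extension is the symmetric algebra of a projective module.

\medskip
Now let $R$ contain a field $k$. An $R$-algebra $A$ is a \emph{separable $\A^2$-form} over $R$ if $A\otimes_kk'=(R\otimes_kk')^{[2]}$ for a separable extension $k'$ of $k$. Such a form is known to be locally trivial when $R$ is a field \cite{K}, a one-dimensional Noetherian domain containing $\bQ$ \cite[Theorem 3.7]{DGL}, or a Dedekind domain \cite[Theorem 2.9]{GG}. Ghosh \cite{Gh} answers the case $n=2$ of the next question affirmatively over normal one-dimensional bases.

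\medskip\noindent
{\bf Question 3} (\cite[Question 2]{Gh}){\bf.} Is every \'etale locally trivial $\A^n$-bundle Zariski locally trivial?

\medskip
The answer is negative for $n=2$ over a smooth surface (Theorem \ref{form}).

\medskip\noindent
{\bf Theorem E.} Let $k$ be a field which is not separably closed and $R=k[a,t]$. There is an $R$-algebra $A$ and a finite Galois extension $k'$ of $k$ such that $A\otimes_kk'=k'[a,t]^{[2]}$, but $A\otimes_Rk[[a,t]]\neq k[[a,t]]^{[2]}$.

\medskip
The degree reduction in the proof of Theorem B comes from \cite{S} and \cite{GG}. The examples are glued over the punctured plane, as in the work on V\'en\'ereau polynomials in \cite{KZ} and \cite{BP}, and the formulas \eqref{UV} below are modelled on the example of Bhatwadekar and Dutta (see \cite[Section 7]{G}). Passing to initial forms to distinguish a ring from a polynomial ring goes back to Makar-Limanov \cite{ML}, and is also used in \cite{O}. The fact that a limit of variables is a polynomial in a variable is due to Furter \cite{F} over $\bC$; we reprove the version we need.

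\section{Main Theorems}

We begin with the known results that we use. The first is due to Jung \cite{J} and van der Kulk \cite{vdK}.

\begin{thm}\label{jvdk}
Let $k$ be a field. Every $k$-automorphism of $k[x,y]$ is a composite of affine and triangular automorphisms. The highest degree form of a variable of $k[x,y]$ is a scalar multiple of a power of a linear form over $k$.
\end{thm}

The next three results are \cite[2.11]{AEH}, the theorem of Bass--Connell--Wright \cite{BCW} and Suslin, and \cite[Theorem 3]{K}.

\begin{thm}\label{aeh}
A normal $k$-subalgebra of $k^{[n]}$ of transcendence degree one over the field $k$ is $k^{[1]}$.
\end{thm}

\begin{thm}\label{bcw}
If $A$ is a finitely presented $R$-algebra and $A_\m=R_\m^{[n]}$ for all maximal ideals $\m$ of $R$, then $A\cong\Sym_R(P)$ for a projective module $P$ of rank $n$.
\end{thm}

\begin{thm}\label{kam}
If $k'/k$ is a finite separable field extension and $A$ is a $k$-algebra with $A\otimes_kk'=k'^{[2]}$, then $A=k^{[2]}$.
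\end{thm}

We also need a result of Asanuma \cite[Corollary 4.9]{A}, in the form given in \cite[Theorem 2.7]{BD}.

\begin{thm}\label{asa}
Let $B$ be a DVR with field of fractions $L$ and residue field $\kappa$. Let $X,Y\in B[u,v]$ satisfy $L[X,Y]=L[u,v]$. If their images $\overline X,\overline Y\in\kappa[u,v]$ are nonconstant, then one of $\deg\overline X$, $\deg\overline Y$ divides the other.
\end{thm}

\begin{rem}\label{asa2}
Theorem \ref{asa} holds for every local domain $B$. Indeed, choose a finitely generated subring of $B$ which contains the coefficients of $X,Y$, and over whose field of fractions $u,v$ are polynomials in $X,Y$. Its localisation $B_0$ at the contraction of the maximal ideal of $B$ is Noetherian, hence is dominated by a DVR $B_1$ (\cite[7.1.7]{EGA}). An element of $B_0$ is a unit in $B$ if and only if it is a unit in $B_1$. So the two degrees can be computed over $B_1$.
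\end{rem}

The following lemma is standard.

\begin{lem}\label{inv}
Let $D$ be a domain with field of fractions $L$. Let $P,Q\in D[U,V]$ have no constant terms, and let their linear parts form a matrix in $\mathrm{GL}_2(D)$. If $L[P,Q]=L[U,V]$, then $D[P,Q]=D[U,V]$.
\end{lem}

\begin{proof}
The formal inverse of $(P,Q)$ has coefficients in $D$, and it coincides with the polynomial inverse over $L$.
\end{proof}

The next proposition is the main step towards Theorem B. Its second assertion will be used again for Theorems C and E.

\begin{prop}\label{rank1}
Let $(R,\m)\subseteq(R',\m')$ be valuation rings of rank one with $\m'\cap R=\m$. Let $K$ be the field of fractions of $R$ and $\kappa=R/\m$. Let $A$ be an $\A^2$-fibration over $R$ with $A\otimes_RR'=R'^{[2]}$. Then $A=R^{[2]}$.

Moreover, let $X\in A$ be a variable of $A\otimes_RK$ whose image $\overline X\in A/\m A$ is not in $\kappa$. Then there are $X_1,Y_1\in A$ with $A=R[X_1,Y_1]$ and $\overline X\in\kappa[\overline{X_1}]$.
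\end{prop}

\begin{proof}
Let $K'$ and $\kappa'$ be the field of fractions and the residue field of $R'$, and write $A':=A\otimes_RR'=R'[u,v]$. The ring $R'$ is faithfully flat over $R$, and $K\otimes_RR'=K'$. We regard $A/\m A$ as a subring of $\kappa'[u,v]$, and $\deg$ is the total degree in $u,v$. We make two observations.

\smallskip
(1) If the images of $G_1,\dots,G_r\in A$ in $A/\m A$ are algebraically independent over $\kappa$, then $K[G_1,\dots,G_r]\cap A=R[G_1,\dots,G_r]$. Indeed, a polynomial in the $G_i$ over $R$ with a unit coefficient does not lie in $\m A$.

\smallskip
(2) Let $M$ be a torsion-free $R$-module, $M'=M\otimes_RR'$ and $0\neq g\in M$. If $K'g\cap M'$ is cyclic, then $Kg\cap M$ contains an element outside $\m M$. Indeed, $(Kg\cap M)\otimes_RR'=K'g\cap M'$ by flatness. So $Kg\cap M$ is finitely generated by faithful flatness, and hence cyclic. A generator is not divisible in $M$ by any element of $\m$, so it is not in $\m M$.

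\smallskip
By (1) with $r=0$, the module $M=A/R$ is torsion-free, and $M'$ is free. Applying (2) to the class of a variable of $A\otimes_RK$, we obtain an element $X$ as in the statement. It is therefore enough to prove the second assertion. We use induction on $\deg\overline X$.

Choose $Y_0\in A$ with $A\otimes_RK=K[X,Y_0]$. We claim that
\begin{equation}\label{best}
Y_0-f(X)=cH\quad\text{with } f\in R'^{[1]},\ c\in R',\ H\in A',\ \overline H\notin\kappa'[\overline X].
\end{equation}
Order the monomials in $u,v$ by degree and then lexicographically, and let $\omega\ne1$ be the leading monomial of $\overline X$. Write $X=X'+\epsilon X''$, where $0\ne\epsilon\in\m'$ and $X'$ has leading monomial $\omega$ with a unit coefficient. Let $E$ be the $R'$-span of the monomials which are not of the form $\omega^i$, $i\geqslant 0$. Then $A'=R'[X']+E$, so $A'=R'[X]+E+\epsilon A'$. By iteration,
\[
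A'=R'[X]+E+\epsilon^nA'\qquad\text{for all }n\geqslant 1.
\]
The Jacobian $j$ of $X,Y_0$ with respect to $u,v$ is a nonzero element of $R'$. As $R'$ has rank one, we can fix $n$ with $j\notin\epsilon^nR'$. Write $Y_0=f(X)+e+\epsilon^nh$ with $e\in E$ and $h\in A'$. Since $j$ is also the Jacobian of $X$ and $Y_0-f(X)$, we have $e\notin\epsilon^nA'$. Thus $e=ce_1$ with $e_1\in E\setminus\m'A'$ and $\epsilon^n/c\in\m'$. Put $H=e_1+(\epsilon^n/c)h$. Then $\overline H=\overline{e_1}$ is nonzero and involves no power of $\omega$. Hence $\overline H\notin\kappa'[\overline X]$, which proves \eqref{best}.

By (1), $M=A/R[X]$ is torsion-free. By \eqref{best}, the class of $H$ generates $K'Y_0\cap M'$. So (2) gives $Y\in A$ with
\[
A\otimes_RK=K[X,Y]\qquad\text{and}\qquad\overline Y\notin\kappa[\overline X].
\]
If $\overline X,\overline Y$ are algebraically independent, then $A=R[X,Y]$ by (1), and we are done.

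Otherwise apply Theorem \ref{aeh} to the algebraic closure of $\kappa[\overline X,\overline Y]$ in $A/\m A=\kappa^{[2]}$. This gives $W$ with $\overline X,\overline Y\in\kappa[W]$. Among the pairs $X_2,Y_2\in A$ with
\[
K[X_2,Y_2]=K[X,Y]\qquad\text{and}\qquad\kappa[\overline{X_2},\overline{Y_2}]=\kappa[\overline X,\overline Y],
\]
choose one for which $\deg_W\overline{X_2}+\deg_W\overline{Y_2}$ is least, constants having degree $0$. Suppose both images are nonconstant. On $\kappa[W]$ the function $\deg$ is a fixed multiple of $\deg_W$. So by Remark \ref{asa2} we may assume that $\deg_W\overline{Y_2}=s\deg_W\overline{X_2}$ for an integer $s$. Replacing $Y_2$ by $Y_2-\lambda X_2^s$ for a suitable $\lambda\in R$ lowers the sum, a contradiction.

We may therefore assume that $\overline{Y_2}\in\kappa$. Then $\overline X$ is a polynomial in $\overline{X_2}$. This polynomial has degree at least two, because $\overline Y\notin\kappa[\overline X]$. Hence $0<\deg\overline{X_2}<\deg\overline X$, and the induction hypothesis applied to $X_2$ completes the proof.
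\end{proof}

We can now prove Theorem B.

\begin{thm}\label{prufer}
Let $A$ be an $\A^2$-fibration over a Pr\"ufer domain $R$. Let $S\supseteq R$ be a domain with $\m S\neq S$ for all maximal ideals $\m$ of $R$. If $A\otimes_RS=S^{[2]}$, then $A\cong\Sym_R(P)$ for a projective module $P$ of rank two.
\end{thm}

\begin{proof}
By Theorem \ref{bcw} we may assume that $(R,\m)$ is a valuation ring. Choose a valuation ring $R'\supseteq S$ dominating $R$ (\cite[Theorem 10.2]{M}). For primes $\p\subseteq\q$ of $R$, write $\p\sim\q$ if $A$ becomes trivial over $R_\q/\p R_\q$. We have to show that $0\sim\m$.

\smallskip\noindent
{\it Step} 1: If $\p\subsetneq\q$ and no prime lies strictly between them, then $\p\sim\q$.

Take $c\in\q\setminus\p$. The ideals $\p'=\bigcap_nc^nR'$ and $\q'=\sqrt{cR'}$ are adjacent primes of $R'$ lying over $\p$ and $\q$. Apply Proposition \ref{rank1} to $R_\q/\p R_\q\subseteq R'_{\q'}/\p'R'_{\q'}$.

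\smallskip\noindent
{\it Step} 2: If $\p\sim\q$ and $\q\sim\rr$, then $\p\sim\rr$.

We may assume that $\p=0$ and $\rr=\m$. Since $\q R_\q=\q$, the ring $R$ is the fibre product of $R_\q$ and $R/\q$ over $\kappa(\q)$. By flatness, $A$ is the fibre product of $A_\q$ and $A/\q A$ over $A\otimes_R\kappa(\q)$. By Theorem \ref{jvdk}, every automorphism of $\kappa(\q)^{[2]}$ lifts to $R_\q^{[2]}$. So we can choose pairs of generators of $A_\q$ and of $A/\q A$ with the same image in $A\otimes_R\kappa(\q)$. They define a map $R^{[2]}\to A$ which is a fibre product of isomorphisms, and hence an isomorphism.

\smallskip\noindent
{\it Step} 3: If $\q\neq0$, then $\p\sim\q$ for some $\p\subsetneq\q$. If $\q\neq\m$, then $\q\sim\rr$ for some $\rr\supsetneq\q$.

If $\q$ has an adjacent prime on the relevant side, use Step 1. If not, then $\kappa(\q)$ is the direct limit of the rings $R_\q/\p R_\q$ with $\p\subsetneq\q$, respectively of the rings $R_\rr/\q R_\rr$ with $\rr\supsetneq\q$. Since $A$ is finitely presented and is trivial over $\kappa(\q)$, it is trivial over one of these rings.

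\smallskip
Now let $\q$ be the union of all primes $\p$ with $0\sim\p$. Then $0\sim\p$ for every $\p\subsetneq\q$, so $0\sim\q$ by Steps 2 and 3. If $\q\neq\m$, the same steps give $0\sim\rr$ for some $\rr\supsetneq\q$, which is impossible. Hence $0\sim\m$.
\end{proof}

\begin{cor}\label{blowup}
Let $A$ be an $\A^2$-fibration over a domain $R$. Suppose that $A\otimes_RS=S^{[2]}$ for a domain $S\supseteq R$ integral over $R$. Then $\Spec(A)$ becomes Zariski locally trivial over the blow-up of $\Spec(R)$ along some nonzero finitely generated ideal.
\end{cor}

\begin{proof}
Let $K$ be the field of fractions of $R$, and let $V\supseteq R$ be a valuation ring of $K$. The domain $V[S]$ is integral over $V$, so $A\otimes_RV=V^{[2]}$ by Theorem \ref{prufer}. Hence $A$ is already trivial over a finitely generated $R$-subalgebra of $V$. The space of all such $V$ is quasi-compact (\cite[Theorem 10.5]{M}). So there are finitely many such subalgebras $R_1,\dots,R_s$ such that every $V$ contains one of them.

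Write $R_i=R[I_i/g_i]$, with $I_i$ a finitely generated ideal and $0\ne g_i\in I_i$, and blow up $I_1\cdots I_s$. A local ring $\mathcal O$ of the blow-up is dominated by some $V$, and $V\supseteq R_i$ for some $i$. The ideal $I_i\mathcal O$ is principal, say $h\mathcal O$. The element $g_i/h\in\mathcal O$ is a unit in $V$, hence in $\mathcal O$. Thus $R_i\subseteq\mathcal O$, and $A$ is trivial near the corresponding point.
\end{proof}

We turn to the examples. Both come from one construction. Let $k$ be a field, $R=k[a,t]$, $K=k(a,t)$ and $\delta\in\{1,2\}$. We assign weights
\[
\wt a=1,\qquad\wt t=\delta,\qquad\wt x=\delta-1,\qquad\wt y=0 .
\]
From now on \emph{homogeneous} refers to these weights, while \emph{degree} and \emph{linear part} refer to the indeterminates $x,y$ unless we say otherwise. Fix an integer $d\geqslant2$ and a nonconstant squarefree homogeneous $N\in R$ which is not divisible by $a$. Fix also homogeneous elements
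\[
\ell=x+\lambda y,\qquad F=y-\xi\ell^d-\eta\ell,
\]
where $\lambda,\eta\in R[1/a]$ and $\xi$ is an integer power of $a$. Note that $R[1/a][\ell,F]=R[1/a][x,y]$. Define
\begin{equation}\label{defA}
A:=R[1/N][x,y]\ \cap\ R[1/a][\ell,F/N].
\end{equation}
This is a graded $R$-algebra with
\begin{equation}\label{charts}
A[1/N]=R[1/N][x,y],\qquad A[1/a]=R[1/a][\ell,F/N],\qquad A\cap K=R.
\end{equation}
Being an intersection of two submodules of $R[1/aN][x,y]$, it commutes with flat base change.

For coprime $\alpha,\beta\in R$, let $N_{\alpha,\beta}$ be the product of the prime factors of $N$ which divide $\beta-\lambda\alpha$ in $R[1/a]$. These are the primes modulo which $\alpha x+\beta y$ is proportional to $\ell$. The next proposition is our obstruction to triviality.

\begin{prop}\label{obstr}
Suppose that $A$ contains a nonzero homogeneous element of negative weight, and that
\begin{equation}\label{star}
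\wt N_{\alpha,\beta}\leqslant d\cdot\wt(\alpha x+\beta y)
\end{equation}
for all coprime $\alpha,\beta\in R$ such that $\alpha x+\beta y$ is homogeneous. Then $A\otimes_R\hat R\neq\hat R^{[2]}$, where $\hat R=k[[a,t]]$.
\end{prop}

\begin{proof}
Suppose that $A\otimes_R\hat R=\hat R[P,Q]$. By flatness this is a subring of $\hat K[x,y]$, where $\hat K$ is the field of fractions of $\hat R$, and $\hat K[P,Q]=\hat K[x,y]$. Let $\tau$ be an indeterminate. The substitution
\[
a\mapsto\tau a,\qquad t\mapsto\tau^\delta t,\qquad x\mapsto\tau^{\delta-1}x,\qquad y\mapsto y
\]
defines an injection $\iota:\hat K[x,y]\to K((\tau))[x,y]$ with $\iota(\hat R)\subseteq K[[\tau]]$. The elements $\iota(P),\iota(Q)$ generate $K((\tau))[x,y]$ over $K((\tau))$. Every element of $\iota(A\otimes_R\hat R)$ is a series $\sum_i\tau^iG_i$, with $G_i\in A$ homogeneous of weight $i$.

Since $A$ has an element of negative weight, $\iota(P)$ and $\iota(Q)$ cannot both lie in $K[[\tau]][x,y]$. So we may assume that
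\[
\iota(P)=\tau^sG+(\text{higher powers of }\tau),\qquad s<0,\quad 0\neq G\in A,\quad\wt G=s .
\]
As $A\cap K=R$, we have $G\notin K$. Apply Proposition \ref{rank1} to the algebra $K[[\tau]][x,y]$ over $K[[\tau]]$ and to the element $\tau^{-s}\iota(P)$. It shows that $G$ is a polynomial in a variable of $K[x,y]$. By Theorem \ref{jvdk}, the highest degree form of $G$ is
\[
G^+=\gamma\,(\alpha x+\beta y)^e,\qquad e\geqslant1,\quad\gamma\in K^*,\quad\alpha,\beta\in R\text{ coprime}.
\]
Since $G^+\in R[1/N][x,y]$, Gauss's lemma gives $\gamma\in R[1/N]$. The elements $\gamma$ and $\alpha x+\beta y$ are homogeneous, being factors of the homogeneous element $G^+$.

We now bound the poles of $\gamma$. Put $z=F/N$. We have $y=Nz+\xi\ell^d+\eta\ell$, where $\xi$ is a unit of $R[1/a]$. So $R[1/a][\ell,z]$ is spanned over $R[1/a]$ by the products
\[
\ell^iy^jz^r,\qquad0\leqslant i<d,\quad j,r\geqslant0 .
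\]
Their highest degree forms $(-\xi/N)^r\ell^{i+dr}y^j$ involve pairwise distinct monomials in $\ell,y$. Hence $G^+$ is an $R[1/a]$-linear combination of these forms. On the other hand,
\[
G^+=\gamma\,\bigl(\alpha\ell+(\beta-\lambda\alpha)y\bigr)^e .
\]
Comparing the coefficients of $y^e$ and of $\ell^e$, we get
\[
\gamma\,(\beta-\lambda\alpha)^e\in R[1/a]\qquad\text{and}\qquad N^{\lfloor e/d\rfloor}\gamma\,\alpha^e\in R[1/a].
\]
Let $p$ be a prime factor of $N$. If $p\nmid N_{\alpha,\beta}$, the first relation shows that $\gamma$ has no pole at $p$. If $p\mid N_{\alpha,\beta}$, then $p\nmid\alpha$, and the second shows that the pole has order at most $e/d$. Therefore
\[
s=\wt\gamma+e\wt(\alpha x+\beta y)\geqslant e\Bigl(\wt(\alpha x+\beta y)-\frac1d\wt N_{\alpha,\beta}\Bigr)\geqslant0,
\]
a contradiction.
\end{proof}

We next describe how $A$ can be trivialised after an extension. Let $k'/k$ be a finite separable extension and $S=k'[a,b]$, with $\wt b=1$ and field of fractions $L$. We embed $R$ in $S$ by $t=b$ if $\delta=1$, and by $t=b^2-\varepsilon ab$ for some $\varepsilon\in k$ if $\delta=2$. Then $S$ is a finite free $R$-module. Assume that $N$ is, up to a scalar, a product of distinct linear forms $b-\rho a$ in $S$. For a prime element $q$ of $S$ put
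\[
A(q):=\begin{cases}S_{(q)}[x,y]&\text{if }q\nmid N,\\ S_{(q)}[x,y,F/q]=S_{(q)}[\ell,F/N]&\text{if }q\mid N.\end{cases}
\]

\begin{lem}\label{fib}
Let $U,V$ be homogeneous elements of negative weight such that $S_{(q)}[U,V]=A(q)$ for all $q$. Then $A\otimes_RS=S[U,V]=S^{[2]}$. Moreover, $A$ is an $\A^2$-fibration over $R$ containing a nonzero homogeneous element of negative weight.
\end{lem}

\begin{proof}
Since $S$ is factorial, \eqref{defA} and flat base change give
\[
A\otimes_RS=\bigcap_qA(q)=\bigcap_qS_{(q)}[U,V]=S[U,V].
\]
As $S$ has no negative weights, $A$ must have some. By faithfully flat descent, $A$ is flat and finitely presented over $R$. By \eqref{charts}, all its fibres other than the one at $(a,t)$ are polynomial rings in two indeterminates. The remaining fibre becomes $k'^{[2]}$ over $S/(a,b)=k'$, so it is $k^{[2]}$ by Theorem \ref{kam}.
\end{proof}

We shall find $U,V$ by treating the factors of $N$ one at a time. Call a pair $(U,V)$ in $L[x,y]$ \emph{admissible of type $(i,j)$}, where $i,j\geqslant1$, if the following hold: $U,V$ are homogeneous of weights $-i,-j$; they generate $L[x,y]$ over $L$; and each of them is a linear form plus terms of degree at least $d$.

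Let $\rho\in k'$ and $c=b-\rho a$. For a homogeneous $G\in S_{(c)}[x,y]$, let $G|_\rho\in k'[x,y]$ be obtained by putting $a=1$ and $b=\rho$. Then
\begin{equation}\label{spec}
G\equiv a^{\wt G}\,G|_\rho(x/a^{\delta-1},\,y)\pmod{c\,S_{(c)}[x,y]}.
\end{equation}

\begin{lem}\label{step}
Let $(U,V)$ be admissible of type $(i,j)$ with $i\leqslant j$. Let $c=b-\rho a$ be a factor of $N$ with $S_{(c)}[U,V]=S_{(c)}[x,y]$. Assume one of the following:
\begin{enumerate}
\item[\rm(a)] the linear parts of $F|_\rho$ and $V|_\rho$ are linearly independent;
\item[\rm(b)] $j\leqslant di$.
\end{enumerate}
Then there is an admissible pair $(U',V')$ of type $(i+1,j)$ or $(i,j+1)$ such that $S_{(c)}[U',V']=A(c)$, and $S_{(q)}[U',V']=S_{(q)}[U,V]$ for all primes $(q)\neq(c)$. If {\rm(a)} holds, the type is $(i+1,j)$ and $V'$ has the same linear part as $V$.
\end{lem}

\begin{proof}
The automorphisms of a plane over $k'$ which are linear up to terms of degree at least $d$ form a group $\mathcal G$. It contains $(F|_\rho,\ell|_\rho)$. By \eqref{spec} and the hypothesis on $c$, it also contains $(U|_\rho,V|_\rho)$. Hence there is $(\varphi,\psi)\in\mathcal G$, with $\varphi,\psi\in k'[T_1,T_2]$, such that $F|_\rho=\varphi(U|_\rho,V|_\rho)$.

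Define the order of $T_1^rT_2^s$ to be $ri+sj$. We construct $(\varphi_1,\varphi_2)\in\mathcal G$, with $\varphi$ as one of its components, such that all terms of $\varphi_1$ have order at least $i$ and all terms of $\varphi_2$ have order at least $j$. The condition on $\varphi_1$ is automatic.

\smallskip\noindent
{\it Case} 1: Suppose (a) holds. Then $T_1$ occurs in the linear part of $\varphi$. Replacing $\psi$ by a linear combination of $\varphi$ and $\psi$, we may assume that its linear part is $T_2$. The terms of $\psi$ of order less than $j$ are multiples of powers $T_1^r$ with $r\geqslant d$. We remove them, in increasing order of $r$, by subtracting scalar multiples of $\varphi^r$. Then we take $(\varphi_1,\varphi_2)=(\varphi,\psi)$.

\smallskip\noindent
{\it Case} 2: Suppose (a) fails. Then the linear part of $\varphi$ is a multiple of $T_2$, and by (b) its other terms have order at least $di\geqslant j$. We take $(\varphi_1,\varphi_2)=(\psi,\varphi)$.

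\smallskip
In both cases put
\[
U_1=a^{-i}\varphi_1(a^iU,a^jV),\qquad V_1=a^{-j}\varphi_2(a^iU,a^jV).
\]
By the conditions on orders, $U_1,V_1\in k'[a][U,V]$. They generate $k'(a)[U,V]$, and the determinant of their linear parts in $U,V$ lies in $k'^*$. So $S[U_1,V_1]=S[U,V]$ by Lemma \ref{inv}. The pair $(U_1,V_1)$ is admissible of type $(i,j)$.

In Case 1 we have $U_1|_\rho=F|_\rho$. By \eqref{spec}, $U_1$ is congruent modulo $c$ to $F$ times a power of $a$. Hence
\[
S_{(c)}[U_1/c,V_1]=S_{(c)}[x,y][U_1/c]=A(c),
\]
and $(U',V')=(U_1/c,V_1)$ has the required properties. In Case 2 the same argument applies to $(U',V')=(U_1,V_1/c)$.
\end{proof}

We are ready to prove Theorem C.

\begin{thm}\label{geom}
Let $k$ be a field and $R=k[a,t]$. There is an $\A^2$-fibration $A$ over $R$ which becomes trivial over the integral closure of $R$ in a finite separable extension of $k(a,t)$, and which is not trivial over $\kappa[[a,t]]$ for any field $\kappa\supseteq k$.
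\end{thm}

\begin{proof}
{\it Step} 1: The data. Take $\delta=d=2$. Put $\varepsilon=1$ if $\ch k=2$ and $\varepsilon=0$ otherwise, and embed $R$ in $k[a,b]$ by $t=b^2-\varepsilon ab$. Choose $\mu\in\{1,-1\}$ with $6^6\mu\neq5^5$ in $k$. If $\ch k=2$, then $\mu=1$ works. Otherwise one of the two signs works, since $2\cdot6^6$ and $2\cdot5^5$ cannot both vanish. Let
\[
f(T)=T^6+T+\mu .
\]
A multiple root $\rho$ of $f$ would satisfy $6\rho^5=-1$ and $5\rho=-6\mu$, giving $6^6\mu=5^5$. So $f$ is separable. The difference $f(T)-f(\varepsilon-T)$ is $2T$ if $\varepsilon=0$ and $T^2(T+1)^2$ if $\varepsilon=1$. In both cases it is prime to $f$.

Let $k'$ be the splitting field of $f$, and write $\rho^*=\varepsilon-\rho$ for a root $\rho$ of $f$. We have shown that the twelve elements $\rho,\rho^*$ are distinct. Hence the six values $\rho^2-\varepsilon\rho$ are distinct. The polynomial $w_0$ of degree at most five with $w_0(\rho^2-\varepsilon\rho)=\rho$ for all roots $\rho$ is Galois invariant, so $w_0\in k[T]$. Put $w=w_0(t/a^2)$ and
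\begin{gather*}
J=b^6+a^5b+\mu a^6,\qquad N=J(a,b)\,J(a,\varepsilon a-b)\in R,\\
\ell=x+awy,\qquad F=y-a^{-2}\ell^2+a^{-1}w^4\ell .
\end{gather*}
Let $A$ be given by \eqref{defA}. The ring $S=k'[a,b]$ is the integral closure of $R$ in the finite separable extension $k'(a,b)$. In $S$, the element $N$ is the product of the twelve forms $b-\rho a$ and $b-\rho^*a$. Since $t$ takes the same value at $(1,\rho)$ and $(1,\rho^*)$, we have
\begin{equation}\label{Frho}
F|_{\rho^*}=F|_\rho=y-(x+\rho y)^2+\rho^4(x+\rho y).
\end{equation}

\smallskip\noindent
{\it Step} 2: The six factors of $J$. Put $X=x+by$, $Y=y-a^{-2}X^2$ and
\begin{equation}\label{UV}
U=\frac{a^5Y+b^4X}{J},\qquad W=\frac{(b+\mu a)X-b^2Y}{J},\qquad V=W-a^{-2}U^2 .
\end{equation}
Solving for $X$ and $Y$ gives
\begin{equation}\label{XY}
X=b^2U+a^5W,\qquad Y=(b+\mu a)U-b^4W .
\end{equation}
So $(U,V)$ is admissible of type $(1,4)$, and $S_{(q)}[U,V]=S_{(q)}[x,y]$ whenever $q\nmid aJ$.

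The same equality holds for $q=a$. Indeed, by \eqref{XY},
\[
X=b^2U+a^3U^2+a^5V,\qquad y=(b+\mu a)U-b^4V+a^{-2}(X^2-b^4U^2).
\]
Both elements lie in $S[U,V]$. The determinant of their linear parts in $U,V$ is $-J$, a unit of $S_{(a)}$. So Lemma \ref{inv} applies.

Now let $c=b-\rho a$ be a factor of $J$. Then $a$ is a unit of $S_{(c)}$, so $S_{(c)}[U,V]=S_{(c)}[U,W]=S_{(c)}[X,U]$ by \eqref{XY}. This ring contains $Y$, and hence $x$ and $y$. By \eqref{spec} and \eqref{Frho}, $JU\equiv a^5F\pmod c$. Therefore $S_{(c)}[U,V]=S_{(c)}[x,y,F/c]=A(c)$.

\smallskip\noindent
{\it Step} 3: The other six factors. It remains to treat the primes $b-\rho^*a$. The linear part of $V$ is $((b+\mu a)x+\mu aby)/J$. Thus the linear part of $V|_{\rho^*}$ is a nonzero multiple of $\Lambda(\rho^*)$, where
\[
\Lambda(T)=(T+\mu)x+\mu Ty .
\]
By \eqref{Frho} and $f(\rho)=0$, the linear part of $F|_{\rho^*}$ is
\[
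\rho^4x+(1+\rho^5)y=-\rho^{-2}\Lambda(\rho).
\]
The determinant of $\Lambda(\rho)$ and $\Lambda(\rho^*)$ is $\mu^2(\rho^*-\rho)\neq0$. So condition (a) of Lemma \ref{step} holds at each of the six primes.

We apply the lemma to three of them in turn. The linear part of $V$ does not change, and the type becomes $(2,4)$, $(3,4)$ and $(4,4)$. Before each of the last three applications, the type has entries between $4$ and $6$. So condition (b) holds, after interchanging $U$ and $V$ if necessary. We end with a pair satisfying the hypothesis of Lemma \ref{fib}. Hence $A$ is an $\A^2$-fibration over $R$, it has an element of negative weight, and $A\otimes_RS=S^{[2]}$.

\smallskip\noindent
{\it Step} 4: Nontriviality. Let $\kappa\supseteq k$ be a field. The algebra $A\otimes_k\kappa$ is given by \eqref{defA} with the same data over $\kappa$, and $N$ is still squarefree. We verify \eqref{star} over $\kappa$.

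Let $\alpha x+\beta y$ be homogeneous of weight $m$, with $\alpha,\beta\in\kappa[a,t]$ coprime. Since $1,b$ is a basis of $\kappa[a,b]$ over $\kappa[a,t]$, the element $\beta-b\alpha$ is a nonzero form of degree $m$ in $a,b$. A factor of $N$ of weight $2r$ vanishes at $(a,b)=(1,\rho)$ for exactly $r$ roots $\rho$ of $f$. At such a point $aw$ takes the value $\rho$. So if the factor divides $\beta-aw\alpha$, then $\beta-b\alpha$ vanishes at these $r$ points. Hence $\wt N_{\alpha,\beta}\leqslant2m$, and Proposition \ref{obstr} completes the proof.
\end{proof}

Theorem D is a consequence.

\begin{cor}\label{iff}
For a Noetherian regular domain $R$ containing a field, the following are equivalent.
\begin{enumerate}
\item[\rm(i)] $\dim R\leqslant1$.
\item[\rm(ii)] Every $\A^2$-fibration over $R$ which becomes trivial over the integral closure of $R$ in a finite field extension is the symmetric algebra of a projective module.
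\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{prufer} shows that (i) implies (ii). Suppose that $R$ has a prime $\p$ of height two. Let $k$ be the prime field of $R$, and choose $a,t\in R$ generating $\p R_\p$. By Cohen's structure theorem, the completion of $R_\p$ is $\kappa[[a,t]]$ for a field $\kappa\supseteq k$. In particular $k[a,t]=k^{[2]}$.

Let $A$ and $S=k'[a,b]$ be as in the proof of Theorem \ref{geom}. Then $A\otimes_{k[a,t]}R$ is an $\A^2$-fibration over $R$. The integral closure of $R$ in a suitable finite field extension is an $S$-algebra, compatibly with $k[a,t]$, so the fibration becomes trivial there. It is not trivial over $\kappa[[a,t]]$, and hence not over $R_\p$. Thus (ii) fails.
\end{proof}

Finally we prove Theorem E.

\begin{thm}\label{form}
Let $k$ be a field which is not separably closed and $R=k[a,t]$. There is an $\A^2$-fibration $A$ over $R$ and a finite Galois extension $k'/k$ such that $A\otimes_kk'=k'[a,t]^{[2]}$ and $A\otimes_Rk[[a,t]]\neq k[[a,t]]^{[2]}$.
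\end{thm}

\begin{proof}
There is a separable extension of $k$ of some degree $n\geqslant2$ with two non-conjugate primitive elements $\theta_1,\theta_2$. If $k$ is infinite, take any nontrivial finite separable extension, and let $\theta_2$ be a suitable translate of $\theta_1$ by an element of $k$. If $k$ is finite, take the cubic extension, which has at least six primitive elements.

Let $f_1,f_2$ be the minimal polynomials of $\theta_1,\theta_2$, and let $k'$ be their splitting field. By the Chinese remainder theorem there are $w,h\in k[T]$ with
\[
w(\theta_1)=w(\theta_2)=\theta_1,\qquad h(\theta_1)=0,\qquad h(\theta_2)=1 .
\]
Take $\delta=1$ and $d=2n-2$, and let $A$ be given by \eqref{defA} with
\[
N=a^{2n}f_1(t/a)f_2(t/a),\qquad\ell=x+w(t/a)y,\qquad F=y-\ell^d-h(t/a)\ell .
\]
In $S=k'[a,b]$, where $b=t$, the element $N$ is a product of $2n$ distinct linear forms.

The polynomials
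\[
F_1:=F|_{\theta_1}=y-(x+\theta_1y)^d,\qquad F_2:=F|_{\theta_2}=F_1-(x+\theta_1y)
\]
generate $k'[x,y]$. So the pair
\[
U=\frac{F_1}{b-\theta_1a},\qquad V=\frac{F_2}{b-\theta_2a}
\]
is admissible of type $(1,1)$. The ring $S_{(q)}[U,V]$ equals $A(q)$ for $q=b-\theta_1a$ and $q=b-\theta_2a$, and equals $S_{(q)}[x,y]$ for all other primes.

We apply Lemma \ref{step} to the remaining $2n-2$ factors of $N$ in turn. Before each application the type $(i,j)$, ordered so that $i\leqslant j$, satisfies $i+j\leqslant2n-1$. Hence $j\leqslant d\leqslant di$, and condition (b) holds. By Lemma \ref{fib}, $A$ is an $\A^2$-fibration with an element of negative weight, and $A\otimes_kk'=A\otimes_RS=S^{[2]}$.

It remains to verify \eqref{star}. Let $\alpha x+\beta y$ be homogeneous of weight $m$, with $\alpha,\beta\in R$ coprime. Since $\theta_1\notin k$, the element $\beta-\theta_1\alpha\in k'[a,t]$ is a nonzero form of degree $m$ in $a,t$. The prime $a^nf_i(t/a)$ divides $N_{\alpha,\beta}$ only if this form vanishes at $(1,\theta_i)$. So $N_{\alpha,\beta}$ has at most $m$ prime factors, and
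\[
\wt N_{\alpha,\beta}\leqslant nm\leqslant dm .
\]
The result now follows from Proposition \ref{obstr}.
\end{proof}

\begin{rem}
By \eqref{charts}, the fibrations of Theorems \ref{geom} and \ref{form} are locally trivial away from the origin of the base. We do not know whether their total rings are isomorphic to $k^{[4]}$ as $k$-algebras. Our results do not decide the particular example of Bhatwadekar--Dutta and V\'en\'ereau discussed in \cite[Section 7]{G}.
\end{rem}

\end{document}
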